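\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\fB{\mathcal{B}}
\def\fC{\mathcal{C}}
\def\fF{\mathcal{F}}
\def\fH{\mathcal{H}}
\def\fK{\mathcal{K}}
\def\fL{\mathcal{L}}
\def\fM{\mathcal{M}}
\def\fU{\mathcal{U}}
\def\Cee{\mathbb{C}}
\def\Dee{\mathbb{D}}
\def\En{\mathbb{N}}
\def\U{\mathrm{U}}
\def\eps{\varepsilon}
\def\norm#1{\left\|#1\right\|}
\def\inprod#1#2{\left\langle #1 | #2 \right\rangle}

\begin{document}

\title[Compactifications of unitary groups]
{Eberlein compactifications of unitary groups and property (T) in the norm topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a unital, properly infinite C*-algebra, and let $G$ be the identity component of its unitary group, with the norm topology. We determine all continuous unitary representations $\pi$ of $G$. We show that $\pi$ extends to a homomorphism from the closed unit ball of $A$ into the Eberlein compactification $G^\pi$. This forces $\pi$ to be a direct sum of norm-continuous representations, each coming from a symmetric tensor power of $A$ and its conjugate. It follows that $G$ has property (T), with a Kazhdan set of two elements. For $A=\fB(\ell^2)$ this answers a question asked by Bekka in 2003. We also extend the Kirillov--Ol'shanskii theorem to all properly infinite von Neumann algebras. Our examples include the Cuntz and Calkin algebras, and show that among von Neumann algebras the hypothesis of the classification is necessary.
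\end{abstract}

\maketitle

\section{Preliminaries}

\subsection{Introduction}
Given an infinite-dimensional Hilbert space $H$, the representations of $\U(H)$ which are continuous for the strong operator topology are known from work of Kirillov \cite{kirillov} and Ol'shanskii \cite{olshanskii}. Each is a direct sum of subrepresentations of the mixed tensor powers $H^{\otimes m}\otimes\bar{H}^{\otimes n}$; see the account of Neeb \cite{neeb}. Bekka \cite{bekka} used this to prove that $\U(\ell^2)$ has Kazhdan's property (T) in the strong operator topology, and asked whether it has property (T) in the norm topology. The problem is Question 38 of Pestov's list \cite{pestov}, and we know of no earlier solution.

The norm topology admits many more representations. Pickrell \cite{pickrell} showed that those on separable spaces are continuous for the strong operator topology of $\U(\ell^2)$, but every representation of the Calkin algebra provides one which is not. Belti\c{t}\u{a} and Neeb constructed irreducible representations of unitary groups of C*-algebras from tensor powers \cite{beltitan1}. In \cite{beltitan2}, the work closest to ours, they described the representations which admit a bounded analytic extension to the unit ball. As for property (T), Pestov \cite{pestov1} showed that it fails in the norm topology for the unitaries which are compact perturbations of the identity. Ando, Doucha and Matsuzawa \cite{andodm} established it for the elementary matrix groups $\mathrm{E}_n(A)$, $n\geq 3$, over unital Banach algebras.

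In this article we answer Bekka's question affirmatively, by finding all the representations. We work with the identity component $G$ of the unitary group of any unital, properly infinite C*-algebra $A$. We prove that \emph{every} continuous representation of $G$ extends to the unit ball, and that the representations of $G$ correspond exactly to those of an explicit C*-algebra $\fC(A)$. No separability, smoothness or boundedness is assumed.

The idea which we use comes from Spronk and Stokke \cite{spronks}. They study a representation $\pi$ of a locally compact group through the compact semigroup $G^\pi$, the weak operator closure of $\pi(G)$, and through the algebras of coefficients of mixed tensor powers. In particular they obtain information on the group from idempotents of such semigroups \cite[\S 3.3]{spronks}. For the standard representation of $\U(d)$ they find the non-zero contractions as the spectrum of the algebra generated by the coefficients, with the group as its \v{S}ilov boundary \cite[\S 4.3]{spronks}. The semigroup $G^\pi$ makes sense for any topological group. In our setting, taking powers in $G^\pi$ shows that a vector is almost fixed by unitaries which live in far-out corners of $A$. These corners then provide room to dilate any contraction, so that the whole ball is represented inside $G^\pi$. The description of contractions as double cosets, which enters at this last step, is Ol'shanskii's.

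\subsection{Plan}
Section \ref{sec:balls} concerns completely positive functions on the ball of an arbitrary unital C*-algebra. Its conclusion, Theorem \ref{theo:expansion}, is a form of results of Ando and Choi \cite{andoc}, Arveson \cite{arveson}, and Belti\c{t}\u{a} and Neeb \cite{beltitan2}. We include a direct proof of the version which we need.

The new results are in Section \ref{sec:unitary}. In \S\S\ref{ssec:orthogonal} we use $G^\pi$ to control orthogonal sequences, and in \S\S\ref{ssec:extension} we extend positive definite functions from $G$ to the ball. The classification is Theorem \ref{theo:main}, in \S\S\ref{ssec:classification}. Property (T) is Theorem \ref{theo:kazhdan}, in \S\S\ref{ssec:kazhdan}. In \S\S\ref{ssec:normal} we treat the ultraweak topology on the unitary group of a von Neumann algebra.

Section \ref{sec:examples} contains examples, and shows what goes wrong when $A$ has a trace.

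\subsection{The basic objects}\label{ssec:basic}
Throughout, $A$ is a unital C*-algebra and $\Dee_A$ is its closed unit ball, a $*$-semigroup under multiplication. We let $G=\U_0(A)$ be the group generated by the elements $e^{ih}$, $h=h^*\in A$, with the norm topology. It is the identity component of $\U(A)$, and equals $\U(A)$ if $A$ is a von Neumann algebra.

A \emph{representation} $\pi$ of $G$ is a unitary representation on a Hilbert space $\fH_\pi$ for which each map $u\mapsto\pi(u)\xi$ is continuous. Following \cite{spronks}, its \emph{Eberlein compactification} $G^\pi$ is the weak operator closure of $\pi(G)$. This is a compact $*$-semigroup of contractions, with separately continuous multiplication.

A \emph{real representation} of $A$ is a unital real-linear $*$-homomorphism $\rho:A\to\fB(\fK)$. If $\rho_1,\dots,\rho_d$ are real representations on $\fK$ with mutually commuting ranges, we call
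\[
\tau(x)=\rho_1(x)\cdots\rho_d(x),\qquad x\in\Dee_A,
\]
a \emph{tensor representation of degree $d$}. For $d=0$ we mean $\tau(x)=1$. Each $\rho_j(i1)$ is a skew-adjoint unitary which commutes with all of the ranges. The joint eigenspaces of these operators split $\tau$ into summands on which every $\rho_j$ is either linear or conjugate-linear.

Let $\bar{A}$ be the conjugate C*-algebra. For $m,n\geq 0$, let $\fC_{m,n}$ be the closed linear span of the elements
\[
\Gamma_{m,n}(x)=x^{\otimes m}\otimes\bar{x}^{\otimes n},\qquad x\in\Dee_A,
\]
in the maximal tensor product of $m$ copies of $A$ and $n$ copies of $\bar{A}$; here $\fC_{0,0}=\Cee$. This is a unital C*-algebra. By polarisation it consists of the tensors which are symmetric in each of the two groups of factors. We set
\[
\fC(A)=c_0\text{-}\bigoplus_{m,n\geq 0}\fC_{m,n}.
\]
A non-degenerate representation $\sigma$ of $\fC(A)$ is a direct sum of unital representations $\sigma_{m,n}$ of the summands, and we write
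\[
\Gamma_\sigma(x)=\bigoplus_{m,n\geq 0}\sigma_{m,n}(\Gamma_{m,n}(x)),\qquad x\in\Dee_A.
\]
Since
\begin{equation}\label{eq:lipschitz}
\norm{\Gamma_{m,n}(x)-\Gamma_{m,n}(y)}\leq(m+n)\norm{x-y},
\end{equation}
the restriction $\Gamma_\sigma|_G$ is a representation of $G$.

By the universal property of the maximal tensor product, every direct sum of tensor representations has the form $\Gamma_\sigma$. Conversely, a representation of a C*-subalgebra is contained in the restriction of a representation of the whole algebra \cite[2.10.2]{dixmier}. Hence each $\sigma_{m,n}\circ\Gamma_{m,n}$ is the restriction of a tensor representation of degree $m+n$ to an invariant subspace.

Let $M_\infty(A)$ denote the $\En\times\En$ matrices over $A$ with finitely many non-zero entries, and let $\fM=M_\infty(A)+\Cee 1$, with the operator norm. A \emph{column} is a finitely supported sequence $y=(y_j)$ in $A$. For columns $y,z$ we have $y^*z\in A$ and $yz^*\in M_\infty(A)$, and we put $\norm{y}=\norm{y^*y}^{1/2}$. We call $y$ \emph{isometric} if $y^*y=1$. The standard basis columns are $\eps_1,\eps_2,\dots$.

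If $v$ is a partial isometry in $A$ or in $M_\infty(A)$ with $v^2=0$, we define the \emph{rotation}
\[
R(v)=1-v^*v-vv^*+v-v^*.
\]
It equals $e^{ih}$, where $h$ is a real multiple of $i(v-v^*)$ with $\norm{h}\leq 2$. It satisfies $R(v)v^*v=v$. In particular, if $y,z$ are isometric columns, or isometries in $A$, and $y^*z=0$, then $R(zy^*)y=z$.

\section{Functions on the ball and semigroups of contractions}\label{sec:balls}

In this section $A$ is arbitrary. We fix a bounded continuous function $f:\Dee_A\to\Cee$ which is \emph{completely positive}, meaning that $(y,z)\mapsto f(z^*y)$ is a positive definite kernel on the columns of norm at most $1$.

\subsection{The associated semigroup}
Let $\fF$ be the Hilbert space generated by vectors $[y]$, $\norm{y}\leq 1$, with $\inprod{[y]}{[z]}=f(z^*y)$.

\begin{proposition}\label{prop:semigroup}
The formula $\Pi(x)[y]=[xy]$ defines a $*$-representation of the semigroup $\{x\in\fM:\norm{x}\leq 1\}$ by contractions on $\fF$. It is continuous from the norm topology to the weak operator topology.
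\end{proposition}

\begin{proof}
For a finite sum $\zeta=\sum c_i[y_i]$ write $\zeta_x=\sum c_i[xy_i]$. The norms $\norm{\zeta_x}$ have a bound independent of $x$, and
\[
\norm{\zeta_x}^2=\inprod{\zeta_{x^*x}}{\zeta}\leq\norm{\zeta_{x^*x}}\norm{\zeta}.
\]
Iterating this inequality gives $\norm{\zeta_x}\leq\norm{\zeta}$. So $\Pi(x)$ is a well-defined contraction, and $\Pi$ is multiplicative. The remaining claims follow from $\inprod{\Pi(x)[y]}{[z]}=f(z^*xy)$.
\end{proof}

For $a\in\Dee_A$, let $\Pi_j(a)$ be the image under $\Pi$ of the diagonal matrix with $a$ in place $j$ and $1$ elsewhere. Operators $\Pi_j(a)$ and $\Pi_l(b)$ commute if $j\neq l$. Let
\[
O_j=1-\Pi_j(0),\qquad P_k=\Pi(\eps_1\eps_1^*+\dots+\eps_k\eps_k^*).
\]
These are projections. The $P_k$ commute with every $\Pi_j(a)$ and increase to $1$.

We shall spread one coordinate over several. Let $j\leq k$, and let $\lambda_0,\dots,\lambda_r\geq 0$ have sum at most $1$. Define a scalar contraction $c\in M_\infty(A)$ by
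\[
c\eps_j=\lambda_0^{1/2}\eps_j+\sum_{i=1}^r\lambda_i^{1/2}\eps_{k+i},
\]
by $c\eps_l=\eps_l$ for the other $l\leq k$, and by $c\eps_l=0$ for $l>k$. Put $V=\Pi(c)$. Multiplying matrices gives, for $a,a_0,\dots,a_r$ in $\Dee_A$,
\begin{gather}
\Pi_j(a)\Pi_{k+1}(a)\cdots\Pi_{k+r}(a)V=V\Pi_j(a),\label{eq:intertwine}\\
V^*\Pi_j(a_0)\Pi_{k+1}(a_1)\cdots\Pi_{k+r}(a_r)V
=\Pi_j\Bigl(\sum_{i=0}^r\lambda_ia_i\Bigr)P_k.\label{eq:compress}
\end{gather}
If $\lambda_0=s$ and $\lambda_1=\dots=\lambda_r=h$, we expand $O_l=\Pi_l(1)-\Pi_l(0)$ in (\ref{eq:compress}) to obtain
\begin{equation}\label{eq:difference}
V^*O_{k+1}\cdots O_{k+r}V=\sum_{i=0}^r(-1)^{r-i}\binom{r}{i}\Pi_j(s+ih)P_k.
\end{equation}

\subsection{Homogeneous components}
The operators $\Pi_j(t)$, $0<t\leq 1$, form a weakly continuous semigroup of positive contractions with $\Pi_j(1)=1$. Hence $\Pi_j(t)=t^{N_j}$ for a positive self-adjoint operator $N_j$. By continuity, $\Pi_j(0)$ is the projection onto $\ker N_j$. The spectral projections of $N_j$ commute with all $\Pi_l(a)$ and all $P_k$.

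\begin{proposition}\label{prop:degree}
{\bf (i)} The spectrum of $N_j$ consists of integers.

{\bf (ii)} On $\fL_j=\ker(N_j-1)$, the map $\Pi_j$ is the restriction to $\Dee_A$ of a real representation of $A$.
\end{proposition}

\begin{proof}
{\bf (i)} Let $r\geq 2$ and $s=h=1/(r+1)$. The left side of (\ref{eq:difference}) is positive. Letting $k\to\infty$, we see that the function
\[
\lambda\mapsto\sum_{i=0}^r(-1)^{r-i}\binom{r}{i}(s+ih)^\lambda
\]
is non-negative on the spectrum of $N_j$. By the mean value theorem for finite differences, its value at $\lambda$ is $h^r\lambda(\lambda-1)\cdots(\lambda-r+1)t^{\lambda-r}$ for some $t>0$. This is negative when $r-2<\lambda<r-1$.

{\bf (ii)} Let $\zeta\in\fL_j$ satisfy $P_k\zeta=\zeta$ for some $k\geq j$; such vectors are dense in $\fL_j$. Take $r=1$ and $\lambda_0=\lambda_1=1/2$, and put $l=k+1$. By (\ref{eq:intertwine}) we have $\Pi_j(t)\Pi_l(t)V\zeta=tV\zeta$. So, by (i), $V\zeta$ lies in the sum of the joint eigenspaces on which $(N_j,N_l)$ is $(1,0)$ or $(0,1)$. Thus $V\zeta=\Pi_l(0)V\zeta+\Pi_j(0)V\zeta$, and
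\[
\Pi_j(a)\Pi_l(b)V\zeta=\Pi_j(a)\Pi_l(0)V\zeta+\Pi_j(0)\Pi_l(b)V\zeta.
\]
Applying $V^*$ and (\ref{eq:compress}) yields
\[
\Pi_j\bigl(\tfrac{a+b}{2}\bigr)\zeta=\Pi_j\bigl(\tfrac{a}{2}\bigr)\zeta+\Pi_j\bigl(\tfrac{b}{2}\bigr)\zeta.
\]
Also $\Pi_j(ta)=t\Pi_j(a)$ on $\fL_j$ for $0\leq t\leq 1$. Therefore $a\mapsto C\,\Pi_j(a/C)|_{\fL_j}$, where $C>\norm{a}$, does not depend on $C$, and is additive and positively homogeneous on $A$. It is thus real-linear. It is unital, multiplicative and $*$-preserving because $\Pi_j$ is.
\end{proof}

\begin{theorem}\label{theo:expansion}
There are tensor representations $\tau_d$ of degree $d$, and vectors $\eta_d$ with $\sum_d\norm{\eta_d}^2=f(1)$, such that
\[
f(a)=\sum_{d\geq 0}\inprod{\tau_d(a)\eta_d}{\eta_d}\qquad\text{for }a\in\Dee_A.
\]
\end{theorem}

\begin{proof}
Let $\zeta_d$ be the component of $[\eps_1]$ in $\ker(N_1-d)$. Then $P_1\zeta_d=\zeta_d$ and $f(a)=\sum_d\inprod{\Pi_1(a)\zeta_d}{\zeta_d}$. The term with $d=0$ is the constant $\norm{\zeta_0}^2$, since $\Pi_1(a)\Pi_1(0)=\Pi_1(0)$.

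Let $d\geq 1$. By Proposition \ref{prop:degree} (ii), $\tau_d(a)=\Pi_2(a)\cdots\Pi_{d+1}(a)$ defines a tensor representation of degree $d$ on $\fK_d=\fL_2\cap\dots\cap\fL_{d+1}$. Form $V$ with $j=k=1$, $r=d$, $\lambda_0=0$ and $\lambda_1=\dots=\lambda_d=1/d$. The first row of $c$ is zero, so (\ref{eq:intertwine}) reads
\[
\Pi_2(a)\cdots\Pi_{d+1}(a)V=V\Pi_1(a).
\]
Hence $V\zeta_d$ lies in the subspace on which $N_2+\dots+N_{d+1}=d$. On the range of $O=O_2\cdots O_{d+1}$ each of these $d$ summands is at least $1$. Consequently
\[
\eta_d=(d^d/d!)^{1/2}\,OV\zeta_d
\]
belongs to $\fK_d$. By (\ref{eq:difference}), $V^*OV$ acts on $P_1\ker(N_1-d)$ as the scalar
\[
\sum_{i=0}^d(-1)^{d-i}\binom{d}{i}(i/d)^d=d!/d^d.
\]
So $\inprod{\tau_d(a)\eta_d}{\eta_d}=\inprod{\Pi_1(a)\zeta_d}{\zeta_d}$. Taking $a=1$ gives the assertion about norms.
\end{proof}

\section{Compactifications of unitary groups}\label{sec:unitary}

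For this section we assume that $A$ is \emph{properly infinite}: it contains isometries $a,b$ with $a^*b=0$. The elements $s_j=b^{j-1}a$, $j\in\En$, then satisfy $s_i^*s_j=\delta_{ij}1$.

\subsection{Orthogonal sequences}\label{ssec:orthogonal}
The next result is the point at which continuity for the norm topology is exploited.

\begin{proposition}\label{prop:orthogonal}
Let $(h_\nu)$ be a bounded sequence of self-adjoint elements of $A$ with $h_\nu h_\mu=0$ for $\nu\neq\mu$. Then $\pi(e^{ih_\nu})\to 1$ strongly, for every representation $\pi$ of $G$.
\end{proposition}

\begin{proof}
Fix $\xi\in\fH_\pi$, $\gamma>0$ and a free ultrafilter $\fU$ on $\En$. Choose $\delta>0$ such that $\norm{\pi(u)\xi-\xi}\leq\gamma$ whenever $u\in G$ and $\norm{u-1}\leq\delta$. Choose $k\in\En$ with $\sup_\nu\norm{h_\nu}\leq k\delta$, and put $u_\nu=e^{ih_\nu/k}$. By orthogonality, every product of the $u_\nu$ with distinct indices is within $\delta$ of $1$.

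Let $T=\lim_\fU\pi(u_\nu)$ in $G^\pi$. Multiplication in $G^\pi$ is separately continuous, so
\[
T^N=\lim_{\nu_1\to\fU}\cdots\lim_{\nu_N\to\fU}\pi(u_{\nu_1}\cdots u_{\nu_N}),
\]
where the indices may be taken distinct. Closed balls of $\fH_\pi$ are weakly closed, so $\norm{T^N\xi-\xi}\leq\gamma$ for all $N$. By the mean ergodic theorem, the averages of the vectors $T^N\xi$ converge to a vector $\eta$ with $T\eta=\eta$ and $\norm{\eta-\xi}\leq\gamma$.

The unitaries $\pi(u_\nu)$ converge weakly to $T$ along $\fU$, so $\pi(u_\nu)\eta\to\eta$ in norm along $\fU$. The same holds for their $k$th powers. Hence $\lim_\fU\norm{\pi(e^{ih_\nu})\xi-\xi}\leq 2\gamma$. As $\gamma$ and $\fU$ were arbitrary, the result follows.
\end{proof}

\subsection{Extension of coefficients to the ball}\label{ssec:extension}
Let $\hat{G}\subset\fM$ be the group generated by the elements $e^{ih}$, $h=h^*\in M_\infty(A)$. Let $K=\{g\in\hat{G}:g\eps_1=\eps_1\}$. For $u\in G$, the diagonal matrix $u\oplus 1$ with entries $u,1,1,\dots$ lies in $\hat{G}$. For $x\in\Dee_A$ we put
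\[
y_x=\eps_1x+\eps_2(1-x^*x)^{1/2},\qquad g_x=R(y_x\eps_3^*)R(\eps_3\eps_1^*).
\]
Then $g_x\in\hat{G}$ depends continuously on $x$. We have $g_x\eps_1=y_x$, so $(g_x)_{11}=x$.

\begin{proposition}\label{prop:cosets}
{\bf (i)} The group $\hat{G}$ is transitive on isometric columns, and $K$ is transitive on those whose first entry is zero.

{\bf (ii)} The group $K$ is generated by the elements $e^{ih}$, where $h=h^*\in M_\infty(A)$ has zero first row and column.

{\bf (iii)} If $g\in\hat{G}$ and $x=g_{11}$ satisfies $\norm{x}<1$, then $g\in Kg_xK$.
\end{proposition}

\begin{proof}
{\bf (i)} Given isometric columns $y,z$, choose $l>1$ outside their supports. Then $R(z\eps_l^*)R(\eps_ly^*)$ sends $y$ to $z$. It fixes $\eps_1$ if $y_1=z_1=0$.

{\bf (ii)} Let $g=e^{ih_1}\cdots e^{ih_r}$ belong to $K$, with each $h_l$ supported in the first $N$ rows and columns. Let $c$ be the permutation matrix which exchanges $\eps_1$ and $\eps_{N+1}$. The unitary $g$ fixes both of these columns, so $g=cgc^*$. Each $ch_lc^*$ has zero first row and column.

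{\bf (iii)} Since $1-x^*x$ is invertible, $g\eps_1=\eps_1x+y(1-x^*x)^{1/2}$ for an isometric column $y$ with $y_1=0$. By (i) there is $k\in K$ with $k\eps_2=y$. Then $kg_x\eps_1=g\eps_1$, so $g\in kg_xK$.
\end{proof}

We now fit $\hat{G}$ into $G$ in a way which asymptotically preserves every representation. Put $t_\nu=s_3s_\nu$ and $q_\nu=t_\nu t_\nu^*$. The projections $q_\nu$ are pairwise orthogonal. For fixed $\nu$, the elements
\[
v_{\nu,1}=1-q_\nu+t_\nu s_1t_\nu^*,\qquad v_{\nu,j}=t_\nu s_j\quad(j\geq 2)
\]
are isometries with pairwise orthogonal ranges. Hence
\[
\theta_\nu(x+\lambda 1)=\sum_{i,j}v_{\nu,i}\,x_{ij}\,v_{\nu,j}^*+\lambda 1,
\qquad x\in M_\infty(A),\ \lambda\in\Cee,
\]
defines a contractive unital $*$-homomorphism $\theta_\nu:\fM\to A$. It takes $\hat{G}$ into $G$. We have $(1-q_\nu)v_{\nu,1}=1-q_\nu$, and $(1-q_\nu)v_{\nu,j}=0$ for $j\geq 2$. Therefore
\begin{equation}\label{eq:corner}
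(1-q_\nu)\bigl(\theta_\nu(g)-g_{11}\bigr)(1-q_\nu)=0\qquad\text{for }g\in\fM.
\end{equation}

\begin{proposition}\label{prop:stabilise}
Let $\pi$ be a representation of $G$. Then, in the strong operator topology,

{\bf (i)} $\pi(\theta_\nu(k))\to 1$ for each $k\in K$; and

{\bf (ii)} $\pi(\theta_\nu(u\oplus 1))\to\pi(u)$ for each $u\in G$.
\end{proposition}

\begin{proof}
{\bf (i)} If $h=h^*\in M_\infty(A)$ has zero first row and column, then $\theta_\nu(h)\in q_\nu Aq_\nu$. Now apply Propositions \ref{prop:orthogonal} and \ref{prop:cosets} (ii).

{\bf (ii)} The elements $u$ for which the assertion holds form a subgroup of $G$. This subgroup is closed, since the $\theta_\nu$ are contractive and each map $u\mapsto\pi(u)\xi$ is uniformly continuous in norm.

Let $e_1=s_1s_1^*$, $e_2=s_2s_2^*$ and $e_3=1-e_1-e_2$, so that $q_\nu\leq e_3$. Every self-adjoint element of $A$ is a sum of self-adjoint elements of the three corners $(1-e_l)A(1-e_l)$. By the Lie--Trotter formula, it suffices to treat $u=e^{ih}$ with $h=h^*$ in one of these corners. We note that
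\[
\theta_\nu(u\oplus 1)=\exp(iv_{\nu,1}hv_{\nu,1}^*).
\]

If $l=3$, then $v_{\nu,1}h=h$, so $\theta_\nu(u\oplus 1)=u$. If $l\in\{1,2\}$, put $r_\nu=s_ls_\nu$ and
\[
w_\nu=R(t_\nu s_1r_\nu^*)\,R(r_\nu t_\nu^*).
\]
Both rotations are exponentials of elements of norm at most $2$ in $p_\nu Ap_\nu$, where $p_\nu=q_\nu+r_\nu r_\nu^*$. The $p_\nu$ are pairwise orthogonal, so $\pi(w_\nu)\to 1$ by Proposition \ref{prop:orthogonal}. We have $w_\nu t_\nu=t_\nu s_1$, and $1-e_l-q_\nu$ is orthogonal to $p_\nu$. Hence
\[
w_\nu(1-e_l)=1-e_l-q_\nu+t_\nu s_1t_\nu^*=v_{\nu,1}(1-e_l).
\]
It follows that $\theta_\nu(u\oplus 1)=w_\nu uw_\nu^*$, whose image under $\pi$ converges to $\pi(u)$.
\end{proof}

\begin{theorem}\label{theo:extension}
Every continuous positive definite function on $G$ extends to a bounded, continuous, completely positive function on $\Dee_A$.
\end{theorem}

\begin{proof}
We may suppose that the function is $\phi=\inprod{\pi(\cdot)\xi}{\xi}$ with $\norm{\xi}=1$. Fix a free ultrafilter $\fU$ and define
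\[
\hat{\phi}(g)=\lim_\fU\phi(\theta_\nu(g)),\qquad g\in\hat{G}.
\]
This is positive definite. It is norm-continuous, as the functions $\phi\circ\theta_\nu$ are equicontinuous. By Proposition \ref{prop:stabilise}, it is $K$-bi-invariant and satisfies $\hat{\phi}(u\oplus 1)=\phi(u)$.

Let $f(x)=\hat{\phi}(g_x)$ for $x\in\Dee_A$. Then $f$ is bounded and continuous. For $u\in G$ we have $g_u\eps_1=(u\oplus 1)\eps_1$, so $f(u)=\phi(u)$. By Proposition \ref{prop:cosets} (iii),
\begin{equation}\label{eq:fcorner}
\hat{\phi}(g)=f(g_{11})\qquad\text{whenever }\norm{g_{11}}<1.
\end{equation}

By continuity, it is enough to check complete positivity on columns $y_1,\dots,y_r$ of norm less than $1$. Let $L\in\En$. Choose distinct indices $\iota(i,l)$, for $i\leq r$ and $l\leq L$, outside the supports of these columns. By Proposition \ref{prop:cosets} (i) there are $g_{i,l}\in\hat{G}$ with
\[
g_{i,l}\,\eps_1=y_i+\eps_{\iota(i,l)}(1-y_i^*y_i)^{1/2}.
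\]
If $(i,l)\neq(j,l')$, the $(1,1)$ entry of $g_{j,l'}^{-1}g_{i,l}$ is $y_j^*y_i$. So for scalars $c_1,\dots,c_r$, (\ref{eq:fcorner}) gives
\begin{align*}
0&\leq\frac{1}{L^2}\sum_{i,j,l,l'}c_i\bar{c}_j\,\hat{\phi}(g_{j,l'}^{-1}g_{i,l})\\
&=\sum_{i,j}c_i\bar{c}_jf(y_j^*y_i)+\frac{1}{L}\sum_i|c_i|^2\bigl(1-f(y_i^*y_i)\bigr).
\end{align*}
Now let $L\to\infty$.
\end{proof}

\subsection{The classification of representations}\label{ssec:classification}
The extension to the ball is canonical, because it can be computed inside the Eberlein compactification.

\begin{proposition}\label{prop:limit}
Let $\sigma$ be a non-degenerate representation of $\fC(A)$, and let $\pi=\Gamma_\sigma|_G$. Then for $x\in\Dee_A$ we have
\[
\Gamma_\sigma(x)=\lim_{\nu\to\infty}\pi(\theta_\nu(g_x))
\]
in the weak operator topology.
\end{proposition}

\begin{proof}
The assertion passes to direct sums and to invariant subspaces. By \S\S\ref{ssec:basic}, we may thus replace $\Gamma_\sigma$ by a tensor representation $\tau=\rho_1\cdots\rho_d$.

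By (\ref{eq:corner}) we can write $\theta_\nu(g_x)=x+q_\nu a_\nu+b_\nu q_\nu$, with $\norm{a_\nu},\norm{b_\nu}\leq 2$. Expand $\prod_j\rho_j(x+q_\nu a_\nu+b_\nu q_\nu)$. Every term other than $\tau(x)$ has a factor $\rho_j(q_\nu a_\nu)$ or $\rho_j(b_\nu q_\nu)$. Since the ranges commute, we can move such a factor to the far left in the first case, and to the far right in the second. The projections $\rho_j(q_\nu)$, $\nu\in\En$, are pairwise orthogonal, and so tend strongly to $0$. Hence each of these terms tends weakly to $0$.
\end{proof}

\begin{theorem}\label{theo:main}
Let $A$ be a unital, properly infinite C*-algebra, and let $\pi$ be a representation of $G=\U_0(A)$. Then

{\bf (i)} $\pi=\Gamma_\sigma|_G$ for a unique non-degenerate representation $\sigma$ of $\fC(A)$ on $\fH_\pi$;

{\bf (ii)} $\Gamma_\sigma$ is a $*$-homomorphism from $\Dee_A$ into $G^\pi$; and

{\bf (iii)} $\sigma(\fC(A))''=\pi(G)''$.
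\end{theorem}

We shall see in Example \ref{ex:trace} that the conclusion is false whenever $A$ has a tracial state.

\begin{proof}
Suppose first that $\pi=\Gamma_\sigma|_G$ for some $\sigma$. Then (ii) follows from Proposition \ref{prop:limit}, which also shows that $\pi$ determines $\Gamma_\sigma$. For $x\in\Dee_A$ and $z\in\Cee$ with $|z|<1$ we have the norm-convergent expansion
\[
\Gamma_\sigma(zx)=\sum_{m,n\geq 0}z^m\bar{z}^n\,\sigma(\Gamma_{m,n}(x)).
\]
Its coefficients are determined by the left side, and lie in the closed span of the values of the left side. The elements $\Gamma_{m,n}(x)$ span a dense subspace of $\fC(A)$. So $\sigma$ is unique, and its range lies in $\pi(G)''$. Clearly $\pi(G)\subset\sigma(\fC(A))''$, and we obtain (iii).

It remains to prove that $\sigma$ exists. By taking direct sums, we may assume that $\pi$ has a cyclic vector $\xi$. By Theorems \ref{theo:extension} and \ref{theo:expansion}, the function $\inprod{\pi(\cdot)\xi}{\xi}$ is a diagonal coefficient of a direct sum of tensor representations. This direct sum has the form $\Gamma_{\sigma'}$. Hence $\pi$ is equivalent to the restriction of $\Gamma_{\sigma'}|_G$ to a closed $G$-invariant subspace. By (iii), applied to $\sigma'$, this subspace reduces $\sigma'$. We take for $\sigma$ the corresponding subrepresentation.
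\end{proof}

\begin{corollary}\label{cor:main}
{\bf (i)} Every representation of $G$ is a direct sum $\bigoplus_{m,n\geq 0}\pi_{m,n}$, where $\pi_{m,n}$ is contained in a tensor representation of degree $m+n$ and
\[
\norm{\pi_{m,n}(u)-\pi_{m,n}(v)}\leq(m+n)\norm{u-v}.
\]

{\bf (ii)} The equivalence classes of irreducible representations of $G$ correspond bijectively to the disjoint union of the spectra of the C*-algebras $\fC_{m,n}$. In particular, every irreducible representation of $G$ is norm-continuous.
\end{corollary}

\begin{proof}
Part (i) follows from Theorem \ref{theo:main} (i), (\ref{eq:lipschitz}) and \S\S\ref{ssec:basic}. Applying Theorem \ref{theo:main} (iii) to a direct sum of two representations shows that the correspondence $\pi\leftrightarrow\sigma$ preserves spaces of intertwiners. This gives (ii).
\end{proof}

\subsection{Property (T)}\label{ssec:kazhdan}
A topological group has \emph{property (T)} if there are a compact set $Q$ and $\kappa>0$ such that
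\[
\max_{u\in Q}\norm{\pi(u)\xi-\xi}\geq\kappa
\]
for every representation $\pi$ without non-zero invariant vectors and every unit vector $\xi$. We then call $Q$ a \emph{Kazhdan set} with constant $\kappa$.

Let $r\geq 2$. We say that $u_1,\dots,u_r\in G$ form a \emph{ping-pong family} if there are pairwise orthogonal projections $p_{\pm 1},\dots,p_{\pm r}$ in $A$ with
\[
u_k(1-p_{-k})u_k^*=p_k\qquad(k=1,\dots,r).
\]
Such families exist. Put $p_{-k}=s_{2k}s_{2k}^*$ and
\[
u_k=R(s_{2k-1}s_{2k}^*)\,R\bigl(s_{2k}(1-p_{-k})\bigr).
\]
The rotation on the right conjugates $1-p_{-k}$ into a subprojection of $p_{-k}$, and the one on the left conjugates $p_{-k}$ onto $s_{2k-1}s_{2k-1}^*$. So $p_k=u_k(1-p_{-k})u_k^*$ lies under $s_{2k-1}s_{2k-1}^*$. We set
\[
\kappa_r=\Bigl(2-\frac{2\sqrt{2r-1}}{r}\Bigr)^{1/2}>0.
\]
The following is a version of the familiar estimate of Kesten \cite{kesten} for free groups.

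\begin{proposition}\label{prop:pingpong}
Let $u_1,\dots,u_r$ be a ping-pong family. Suppose that $\tau$ is a representation of $G$, and $\rho$ is a real representation of $A$ on the same space, with $\tau(u)\rho(a)\tau(u)^*=\rho(uau^*)$. Then $\max_k\norm{\tau(u_k)\xi-\xi}\geq\kappa_r$ for every unit vector $\xi$.
\end{proposition}

\begin{proof}
Write $E_j=\rho(p_j)$, $\alpha_j=\norm{E_j\xi}$ and $\beta_j=\norm{(1-E_j)\xi}$. By hypothesis,
\[
\tau(u_k)=E_k\tau(u_k)(1-E_{-k})+(1-E_k)\tau(u_k)E_{-k}.
\]
We have $t=\sum_j\alpha_j^2\leq 1$ and $\sum_j\beta_j^2=2r-t$. Thus
\[
\sum_{k=1}^r|\inprod{\tau(u_k)\xi}{\xi}|
\leq\sum_j\alpha_j\beta_{-j}\leq\sqrt{t(2r-t)}\leq\sqrt{2r-1}.
\]
So the mean of the numbers $\norm{\tau(u_k)\xi-\xi}^2$ is at least $\kappa_r^2$.
\end{proof}

\begin{theorem}\label{theo:kazhdan}
Let $A$ be a unital, properly infinite C*-algebra. Then $\U_0(A)$, with the norm topology, has property (T). Every ping-pong family of $r\geq 2$ elements is a Kazhdan set with constant $\kappa_r$.

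In particular, the unitary group of any infinite-dimensional Hilbert space has property (T) in the norm topology.
\end{theorem}

\begin{proof}
Let $\pi$ have no non-zero invariant vectors. Then the summand $\pi_{0,0}$ of Corollary \ref{cor:main} (i) is absent. So $\pi$ is contained in a direct sum $\tau$ of tensor representations $\rho_1\cdots\rho_d$, all with $d\geq 1$. Let $\rho$ be the direct sum of their first factors $\rho_1$. Since the other factors commute with $\rho_1$, we have $\tau(u)\rho(a)\tau(u)^*=\rho(uau^*)$. Proposition \ref{prop:pingpong} now applies.
\end{proof}

\subsection{Von Neumann algebras}\label{ssec:normal}
We next identify the representations which are continuous for the ultraweak topology. On unitaries this topology agrees with the $\sigma$-strong topology.

\begin{theorem}\label{theo:normal}
Let $M$ be a properly infinite von Neumann algebra. A representation $\pi$ of $\U(M)$ is continuous for the ultraweak topology if and only if it is contained in a direct sum of tensor representations all of whose factors $\rho_j$ are normal.
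\end{theorem}

For $M=\fB(H)$, commuting normal representations act on separate factors of a Hilbert space tensor product, and we recover the Kirillov--Ol'shanskii theorem. The statement applies equally to factors of types II$_\infty$ and III.

\begin{proof}
Sufficiency is clear. For necessity, use Corollary \ref{cor:main} to embed $\pi$ into a direct sum of tensor representations whose factors are linear or conjugate-linear. Let $\tau=\rho_1\cdots\rho_d$ be one of them, acting on $\fK$. Each $\rho_j$ splits into a normal and a singular part along a projection in the centre of $\rho_j(M)''$ \cite[III.2.14]{takesaki}. This projection commutes with every $\rho_l(M)$. It is therefore enough to show that the singular part of $\rho_j$ contains no unit vector $\zeta$ for which $u\mapsto\tau(u)\zeta$ is $\sigma$-strongly continuous.

Suppose that it does. Then there is a normal positive functional $\psi$ on $M$ such that
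\begin{equation}\label{eq:normalnbhd}
\psi\bigl((u-1)^*(u-1)\bigr)<1\quad\text{implies}\quad\norm{\tau(u)\zeta-\zeta}<\kappa_2.
\end{equation}
Choose $\nu$ so that $q=s_\nu s_\nu^*$ satisfies $\psi(q)<1/8$. By singularity, every non-zero projection of $M$ dominates a non-zero projection $p$ with $\rho_j(p)\zeta=0$ \cite[III.3.8]{takesaki}. Hence $1-q$ is an orthogonal sum of such projections. A suitable finite partial sum $p$ satisfies $\psi(1-q-p)<1/8$. So $e=1-p$ has the properties
\[
e\geq q,\qquad\psi(e)<1/4,\qquad\rho_j(e)\zeta=\zeta.
\]

The algebra $eMe$ is properly infinite, as it contains the isometries $s_\nu s_1e$ and $s_\nu s_2e$. Apply Proposition \ref{prop:pingpong} to this algebra, with the representations $w\mapsto\tau(w+p)$ and $\rho_j|_{eMe}$ on $\rho_j(e)\fK$. We find $w\in\U(eMe)$ such that $u=w+p$ satisfies $\norm{\tau(u)\zeta-\zeta}\geq\kappa_2$. But $(u-1)^*(u-1)\leq 4e$, which contradicts (\ref{eq:normalnbhd}).
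\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The bounded operators}

\begin{example}
Let $A=\fB(H)$, where $H$ is infinite-dimensional.

{\bf (i)} A finite Kazhdan set remains one for any coarser group topology. So Theorem \ref{theo:kazhdan} covers the strong operator topology as well, for $H$ of any dimension. The non-separable case is Question 39 of \cite{pestov}.

{\bf (ii)} Let $H=\ell^2(\mathrm{F}_r)$, where $\mathrm{F}_r$ is free on $a_1,\dots,a_r$. The left translations by the $a_k$ form a ping-pong family: take for $p_{\pm k}$ the projection onto the span of the reduced words which begin with $a_k^{\pm 1}$. For this family the constant $\kappa_r$ cannot be improved. Indeed, the sum of the translations and their inverses has norm $2\sqrt{2r-1}$ \cite{kesten}. This norm is approached on positive radial functions, for which the $r$ displacements are equal.

{\bf (iii)} Maximal tensor products are needed in Theorem \ref{theo:main}. We have $\fC_{1,1}=A\otimes_{\max}\bar{A}$, and by Junge and Pisier \cite{jungep} the quotient map onto $A\otimes_{\min}\bar{A}$ is not injective. Choose an irreducible representation of $\fC_{1,1}$ which does not annihilate the kernel. By Theorem \ref{theo:main}, the corresponding representation of $\U(H)$ is irreducible, and is contained in no Hilbert space tensor product of representations of $A$ and $\bar{A}$.
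\end{example}

\subsection{The Cuntz and Calkin algebras}

\begin{example}
{\bf (i)} The Cuntz algebras $\mathcal{O}_n$, $2\leq n\leq\infty$, are properly infinite and have connected unitary groups \cite{cuntz}. Thus each $\U(\mathcal{O}_n)$ is a separable Banach--Lie group with a Kazhdan set of two elements, and its unitary dual is given by Corollary \ref{cor:main} (ii).

{\bf (ii)} The identity component of the unitary group of the Calkin algebra has property (T). The full unitary group does not, since the Fredholm index maps it continuously onto $\mathbb{Z}$. So the restriction to $\U_0(A)$ in Theorem \ref{theo:kazhdan} is necessary.
\end{example}

\subsection{Algebras with traces}

\begin{example}\label{ex:trace}
Suppose that $A$ has a tracial state, and let $\fK$ be its Gelfand--Naimark space, with cyclic vector $\hat{1}$. The formulas
\[
\rho_1(a)\hat{b}=\widehat{ab},\qquad\rho_2(a)\hat{b}=\widehat{ba^*}
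\]
define a tensor representation of degree $2$, and hence a representation $\sigma$ of $\fC_{1,1}$. The vector $\hat{1}$ is fixed by $G$. Let $\sigma_0$ be the character of the summand $\fC_{0,0}$. Then $\sigma_0$ and $\sigma$ are disjoint representations of $\fC(A)$, but the corresponding representations of $G$ are not disjoint. So Theorem \ref{theo:main} (iii) fails for $\sigma_0\oplus\sigma$.

A von Neumann algebra which is not properly infinite has a tracial state. Hence, among von Neumann algebras, the conclusion of Theorem \ref{theo:main} holds exactly for the properly infinite ones.
\end{example}

\begin{example}
For $A=\mathrm{C}[0,1]$ even the decomposition into norm-continuous summands fails. Let $W$ be an isonormal Gaussian process on the real space $\mathrm{L}^2[0,1]$, defined on a probability space $\Omega$. Let $\pi(e^{ih})$ be multiplication by $\exp(iW(h-h(0)))$ on $\mathrm{L}^2(\Omega)$. This is a representation of $G$.

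Choose an orthogonal sequence of real continuous functions $h_\nu$ with $h_\nu(0)=0$, $|h_\nu|\leq 1$ and equal positive $\mathrm{L}^2$-norms. On a norm-continuous subrepresentation, the operators of multiplication by $W(h_\nu)$ would have a common bound $C$. All of its vectors would then be supported on the event $\{\sup_\nu|W(h_\nu)|\leq C\}$. This event is null, since the $W(h_\nu)$ are independent, identically distributed Gaussians. So $\pi$ has no non-zero norm-continuous subrepresentation.
\end{example}

We do not know whether Corollary \ref{cor:main} (i) remains true for factors of type II$_1$. Our proof does not apply to them, since a trace rules out the homomorphisms $\theta_\nu$.

\begin{thebibliography}{99}

\bibitem{andodm} H. Ando, M. Doucha and Y. Matsuzawa, Large scale geometry of Banach--Lie groups, \emph{Trans. Amer. Math. Soc.} 375 (2022), 2827--2881.

\bibitem{andoc} T. Ando and M.-D. Choi, Non-linear completely positive maps, in \emph{Aspects of Positivity in Functional Analysis}, North-Holland Math. Stud. 122, 1986, 3--13.

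\bibitem{arveson} W. Arveson, Nonlinear states on C*-algebras, in \emph{Operator Algebras and Mathematical Physics}, Contemp. Math. 62, 1987, 283--343.

\bibitem{bekka} M. B. Bekka, Kazhdan's property (T) for the unitary group of a separable Hilbert space, \emph{Geom. Funct. Anal.} 13 (2003), 509--520.

\bibitem{beltitan1} D. Belti\c{t}\u{a} and K.-H. Neeb, Schur--Weyl theory for C*-algebras, \emph{Math. Nachr.} 285 (2012), 1170--1198.

\bibitem{beltitan2} D. Belti\c{t}\u{a} and K.-H. Neeb, Nonlinear completely positive maps and dilation theory for real involutive algebras, \emph{Integral Equations Operator Theory} 83 (2015), 517--562.

\bibitem{cuntz} J. Cuntz, $K$-theory for certain C*-algebras, \emph{Ann. of Math.} 113 (1981), 181--197.

\bibitem{dixmier} J. Dixmier, \emph{C*-algebras}, North-Holland, 1977.

\bibitem{jungep} M. Junge and G. Pisier, Bilinear forms on exact operator spaces and $B(H)\otimes B(H)$, \emph{Geom. Funct. Anal.} 5 (1995), 329--363.

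\bibitem{kesten} H. Kesten, Symmetric random walks on groups, \emph{Trans. Amer. Math. Soc.} 92 (1959), 336--354.

\bibitem{kirillov} A. A. Kirillov, Representations of the infinite-dimensional unitary group, \emph{Dokl. Akad. Nauk SSSR} 212 (1973), 288--290.

\bibitem{neeb} K.-H. Neeb, Unitary representations of unitary groups, in \emph{Developments and Retrospectives in Lie Theory}, Dev. Math. 37, Springer, 2014, 197--243.

\bibitem{olshanskii} G. I. Ol'shanskii, Unitary representations of the infinite-dimensional classical groups $U(p,\infty)$, $SO_0(p,\infty)$, $Sp(p,\infty)$ and the corresponding motion groups, \emph{Funct. Anal. Appl.} 12 (1978), 185--195.

\bibitem{pestov} V. Pestov, Forty-plus annotated questions about large topological groups, in \emph{Open Problems in Topology II}, Elsevier, 2007; arXiv:math/0512564.

\bibitem{pestov1} V. Pestov, Amenability versus property (T) for non-locally compact topological groups, \emph{Trans. Amer. Math. Soc.} 370 (2018), 7417--7436.

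\bibitem{pickrell} D. Pickrell, The separable representations of $U(H)$, \emph{Proc. Amer. Math. Soc.} 102 (1988), 416--420.

\bibitem{spronks} N. Spronk and R. Stokke, Matrix coefficients of unitary representations and associated compactifications, \emph{Indiana Univ. Math. J.} 62 (2013), 99--148.

\bibitem{takesaki} M. Takesaki, \emph{Theory of Operator Algebras I}, Springer, 1979.

\end{thebibliography}

\end{document}
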